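# Semistable reduction for K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every K3 surface over a henselian discretely valued field acquires a Kulikov model after a finite extension. There is no restriction on the characteristic, the residue characteristic or the degree. Consequently the Néron–Ogg–Shafarevich criterion for K3 surfaces, the potential good reduction of CM K3 surfaces, and Taelman's classification of ordinary K3 surfaces over finite fields hold unconditionally.

## 1. Introduction

Let $R$ be a henselian discrete valuation ring with fraction field $K$ and residue characteristic $p>0$. A *Kulikov model* of a K3 surface $X/K$ is a proper, strictly semistable algebraic space $\mathcal X/R$ with generic fibre $X$ and $\omega_{\mathcal X/R}\cong\mathcal O$. We say that $X$ has *good reduction* if it extends to a smooth proper algebraic space over $R$.

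**Theorem A.** *Every K3 surface over $K$ has a Kulikov model after a finite extension of $K$.*

This is Assumption (★) of Liedtke and Matsumoto [LM], on which much of the reduction theory of K3 surfaces has been conditional.

**Corollary B.**

1. *Suppose $R$ is excellent with perfect residue field, and let $\ell\ne p$. Then $H^2(X_{\bar K},\mathbb Q_\ell)$ is unramified if and only if $X$ has good reduction over a finite unramified extension of $K$.*
2. *A K3 surface with complex multiplication over a number field has potentially good reduction at every finite place.*
3. *For every finite field, Taelman's functor [Ta] from ordinary K3 surfaces to lattices with a Frobenius endomorphism and an ample cone is an equivalence.*

Jang [Ja] classified K3 surfaces of Picard number 20 in odd characteristic by combining a lifting theorem with a good reduction theorem for those special surfaces. Part (3) is the corresponding classification for all ordinary K3 surfaces.

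**Previous results.**

- In residue characteristic zero, Kulikov models exist by [KKMS], [Ku] and [PP].
- Maulik and Matsumoto obtained them when $X$ has an ample line bundle $L$ with $p>L^2+4$ [Mau, Mat, LM]. Some elliptic and Kummer cases were also known.
- Bragg and Yang [BY] treated the good reduction case in mixed characteristic, assuming that $p$ is odd and that $X$ has a line bundle of degree prime to $p$. They reduced it to a Hecke orbit conjecture, which D'Addezio and van Hoften proved under a mild hypothesis on $p$ [DvH, Remark 1.2.2]. That approach does not address infinite monodromy.

Recent work still carries (★) as a hypothesis [BT, §2]. Theorem A covers all three types of degeneration, all degrees and all primes, in both mixed and equal characteristic.

**Method.** We study all valuations on the function field of the moduli space at once. Zariski's connectedness theorem lets us propagate the existence of a model from one valuation to others, provided that its *special fibre* does not degenerate further. At the boundary the special fibres are unions of ruled surfaces, so this condition can be checked by hand. This carries Kulikov's theorem into characteristic $p$. The remaining bad locus is then proper, and we show that it is empty.

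The use of twisted sheaves to make the bad locus Hecke stable is due to Bragg and Yang. The principle that finite Hecke orbits are supersingular is Chai's [Ch]. For $p=3$, one input is taken from the preprint [BL].

## 2. Background

All schemes are over $\mathbb Z_{(p)}$. An *RDP K3 surface* is a projective surface with at worst rational double points whose minimal resolution is a K3 surface.

### Models

**(K1)** Rational double points in the fibres of a flat family of surfaces over a henselian DVR can be simultaneously resolved, as an algebraic space, after a finite extension [Ar].

**(K2)** Let $Y$ be a K3 surface with good reduction over a complete discretely valued field with algebraically closed residue field. Let $L$ be nef and big. Then the polarized RDP K3 surface defined by $L$ extends to a flat family of polarized RDP K3 surfaces. For ample $L$ this extension is unique.

For ample $L$, (K2) is in [LM, §4]; see [CLL, §2] for equal characteristic. One flops until $L$ is nef on the special fibre and then contracts. Uniqueness holds because two smooth models agree in codimension one. For nef $L$, flop with respect to $nL+L'$, where $L'$ is ample and $n\gg0$. The Weyl chambers of the special fibre are locally finite, so $L$ becomes nef as well.

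### The Shimura variety

Fix $d\ge1$. Let $\Lambda$ be the primitive K3 lattice of degree $2d$, with signature $(19,2)$. Embed it primitively in a lattice $\tilde\Lambda$ of signature $(20,2)$ that is self-dual at $p$ [IIK, Lemma 2.1]. Fix a prime $\ell\nmid 2dp\operatorname{disc}\tilde\Lambda$ and a sufficiently deep principal level at $\ell$.

Let $\tilde{\mathcal S}$ be the integral canonical model of the GSpin Shimura variety of $\tilde\Lambda$ [KM]. Let $\mathcal S$ be its normalization in the GSpin Shimura variety of $\Lambda$. Then $\mathcal S$ is normal, flat of relative dimension 19, and finite over a Siegel moduli scheme.

It carries the Kuga–Satake abelian scheme $A$ and lisse sheaves $\mathbb L_r\subset\operatorname{End}(T_rA)$ for primes $r\neq p$. The monodromy of $T_rA$ lies in $\operatorname{GSpin}(\Lambda\otimes\mathbb Z_r)$, which acts on $\mathbb L_r$ with kernel the scalars. The monodromy of $\mathbb L_\ell$ is a pro-$\ell$ group.

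Let $F$ be the function field of a component of $\mathcal S$, and put $\Omega=\bar F$. Over $F$ we have the generic polarized K3 surface $\mathbf X$. It has geometric Picard number one, and the primitive part of $H^2(\mathbf X_\Omega,\mathbb Z_r(1))$ is $\mathbb L_r$ [MP1]. We use the following facts.

**(S1)** A discrete valuation of $F$ has a centre on $\mathcal S$ if and only if its inertia group acts on $\mathbb L_\ell$ through a finite group. This is the Néron–Ogg–Shafarevich criterion for $A$.

**(S2)** There is a proper compactification $\mathcal S\subset\mathcal S^\Sigma$ which étale locally has the form $\mathcal Z\times E\subset\mathcal Z\times E(\sigma)$. Here $\mathcal Z$ is normal and flat over $\mathbb Z_{(p)}$, and $E\subset E(\sigma)$ is an affine torus embedding [MP2, Theorem 1].

**(S3)** There is a normal projective compactification $\mathcal S^*$ whose boundary has fibres of dimension at most one. A power of the Hodge line bundle $\omega$ extends to an ample bundle on it [MP2, Theorem 3].

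**(S4)** The moduli stack of primitively quasi-polarized K3 surfaces is flat over $\mathbb Z_{(p)}$ [De]. Its smooth locus contains all surfaces of finite height. On a finite étale cover of this locus, the period map extends to a quasi-finite map to $\mathcal S$, identifying $\mathbb L_\ell$ with primitive cohomology [MP1, KM, IIK].

**(S5)** There are closed subsets $\mathcal S_{\mathbb F_p}=N_1\supset\dots\supset N_{12}$, with $N_{h+1}$ the zero set of a section of a positive power of $\omega$ on $N_h$. On $N_h\setminus N_{h+1}$ the slopes of $A$ are $0,1/h,\dots,1$. The set $N_{12}$ is the supersingular locus.

The last fact is Ogus's height stratification [Og]. Here is an argument valid also for $p=2$. Work on the perfection, with the rank 22 K3 crystal $(M,\Phi)$ coming from $\tilde{\mathcal S}$. Put $M^1=\Phi^{-1}(pM)$, so that $M/M^1=\omega^{-1}$, and put $\Phi_h=p^{1-h}\Phi^h$. Let $N_h$ be the locus where $\Phi_jM\subset M^1$ for all $j<h$.

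On $N_h$ the operator $\Phi_h$ preserves $M$ and $M^1$. Its action on $M/M^1$ is a section of $\omega^{p^h-1}$ cutting out $N_{h+1}$. Where this section is nonzero, $\Phi_h$ is integral and not topologically nilpotent, so the least slope of $\Phi$ is $1-1/h$. By self-duality and the Hodge bound, the slopes different from 1 are then $1\pm1/h$, each with multiplicity $h$. Thus $h\le 11$, and the spin representation gives the slopes of $A$.

Since $\omega$ is ample, and torsion on $N_h\setminus N_{h+1}$, we obtain:

$$\text{every proper subscheme of }N_h\setminus N_{h+1}\ (h\le11)\text{ is finite.}\tag{2.1}$$

Here and below, "proper" means complete.

## 3. A connectedness principle

A *place* of an algebraically closed field is a valuation ring $O\supset\mathbb Z_{(p)}\cdot1$ with that fraction field. Such rings are strictly henselian. A valuation of a finitely generated field is *divisorial* if it comes from a prime divisor on a normal model of finite type over $\mathbb Z_{(p)}$. It is then discrete, with finitely generated residue field. We also call its extensions to the algebraic closure divisorial. Every non-generic point of an integral model is the centre of a divisorial valuation.

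Let $\mathcal K$ be an algebraic stack of finite presentation over $\mathbb Z_{(p)}$, carrying a flat family of polarized surfaces. Fix a smooth surjection $P\to\mathcal K$ with $P$ affine. Points of $\mathcal K$ with values in a place lift to $P$.

**Lemma 3.1.**

(a) *Let $O\subset O'$ be an extension of places and $I$ a constructible subset of $\mathcal K_{\operatorname{Frac}O}$. If some $O'$-point has generic point in $I$, then so does some $O$-point.*

(b) *Let $O\subset O_1$ be places of the same field, and let $\bar O=O/\mathfrak m_{O_1}$. If the closed fibre of $\xi\in\mathcal K(O_1)$ extends over $\bar O$, then $\xi$ extends over $O$.*

*Proof.* Part (a) is Robinson's model completeness theorem for algebraically closed valued fields, applied to $P$. For a trivial valuation it is the Nullstellensatz.

For (b), lift the extension to $P(\bar O)$. By smoothness, $\xi$ lifts to a point of $P(O_1)$ with the same value on the residue field $\kappa$ of $O_1$. These two points glue because $O=O_1\times_\kappa\bar O$. ∎

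Part (a) allows us to pass to complete fields with algebraically closed residue field when constructing models. We do so without comment.

Call a place $O$ of $\Omega$ *$\mathcal K$-good* if some object of $\mathcal K(O)$ has $\mathbf X_\Omega$ as its underlying generic surface. Let $T$ be an integral separated scheme of finite type whose function field $F'\subset\Omega$ is finite over $F$.

**Lemma 3.2.** *There are a proper birational map $\pi:T'\to T$ and an open subset $U\subset T'$ such that a place centred on $T$ is $\mathcal K$-good exactly when its centre on $T'$ lies in $U$.*

*Proof.* Let $I\subset P_{F'}$ be the locus where the surface is geometrically isomorphic to $\mathbf X$. Since $\mathbf X$ has Picard number one, such an isomorphism respects polarizations up to a multiple determined by the degree. Hence $I$ is the image of an Isom scheme of finite type, and is constructible.

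Let $Q$ be its reduced closure in $P\times T$. By [RG], there is a blow-up $T'\to T$ over which the strict transform $Q'$ is flat. Let $U$ be the image of $Q'$, which is open.

A good place $O$ gives a map $\operatorname{Spec}O\to Q'$, so its centre lies in $U$. Conversely, suppose the centre lies in $U$. Then $Q'_O$ is flat with nonempty closed fibre. A point of that fibre is a specialization of a generic point of $Q'_\Omega$, and that generic point lies in $I_\Omega$. Realize this specialization by an extension of $O$ and apply Lemma 3.1(a). ∎

**Proposition 3.3.** *Suppose $T$ is normal and $C\subsetneq T$ is closed and connected. Assume:*

(i) *some place centred in $C$ is $\mathcal K$-good;*

(ii) *for every $\mathcal K$-model of $\mathbf X$ over a divisorial place $O_1$ centred in $C$, its closed fibre extends over every divisorial place of the residue field of $O_1$ that is centred in $C$.*

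*Then every place centred in $C$ is $\mathcal K$-good.*

*Proof.* By Zariski's connectedness theorem, $\pi^{-1}(C)$ is connected. Its intersection with $U$ is open and nonempty. It suffices to show that this intersection is stable under specialization.

Let $y$ belong to it, and let $y'\neq y$ be a specialization. Choose a divisorial place $O_1$ centred at $y$, and a divisorial place of its residue field centred at $y'$. Their composite is centred at $y'$. It is good by (ii) and Lemma 3.1(b). Hence $y'\in U$. ∎

## 4. Kulikov surfaces and their reduction

A *Kulikov surface* is a connected projective surface $Y=\bigcup V_i$ over an algebraically closed field, with $\omega_Y\cong\mathcal O_Y$ and $H^1(\mathcal O_Y)=0$. It must have simple normal crossings, except for finitely many RDPs off the double locus, and be of one of the following two types. Write $\tilde Y=\bigcup\tilde V_i$ for the resolution of the RDPs, $C_e$ for the double curves, and $D_i\in|-K_{V_i}|$ for the double locus on $V_i$.

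- **Type II.** The components form a chain $V_0,\dots,V_n$, with $n\geq1$, and the double curves have genus one. The ends are rational. Each other component is birationally ruled, with $D_i$ a pair of disjoint sections.
- **Type III.** The components are rational, each $D_i$ is a cycle of rational curves, and the dual complex is a 2-sphere.

We use Kulikov's theorem in its projective form. It follows from semistable reduction and the semistable minimal model program; see [KKMS], [Ku], [Mau, §4] and [LM, §2].

**(K3)** In residue characteristic zero, a K3 surface has, after a finite extension, a projective model with trivial dualizing sheaf whose special fibre is an RDP K3 surface or a Kulikov surface. In the latter case the model is strictly semistable along the double locus.

### Two stacks

Let $\mathcal K_{\rm I}$ be the stack of RDP K3 surfaces with an ample line bundle of degree $2d$, not necessarily primitive.

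The *discrete type* $\tau$ of a polarized Kulikov surface consists of its dual complex, with numbered vertices, and the Hilbert polynomials of the surface, its components and its double curves. Let $\mathcal K_\tau$ parametrize flat polarized families $(\mathcal Y,H)$ with the given total Hilbert polynomial, together with a line bundle $L_i$ and a section $s_i$ for each vertex. We require the following on every geometric fibre. The bundle $\bigotimes L_i$ is trivial, and either

- the fibre is an RDP K3 surface and all $s_i$ are nowhere zero, or
- the fibre is a Kulikov surface of discrete type $\tau$, and $s_i$ has zero scheme $V_i$.

**Lemma 4.1.** *These stacks are algebraic of finite presentation. In a family in $\mathcal K_\tau$, the product $t=\prod s_i$ is locally a function on the base. Along the double locus the family is étale locally $xy=t$ or $xyz=t$ in affine 3-space.*

*Proof.* Polarized families with line bundles and sections form an algebraic stack locally of finite presentation. Restrict to the open substack with connected reduced Gorenstein fibres and $H^1(\mathcal O)=0$. There, fibrewise triviality of a line bundle is an open condition, and implies triviality locally on the base. Impose it on $\omega$ and $\bigotimes L_i$.

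At a double or triple point of a Kulikov fibre, trivialize the $L_i$ so that the sections vanishing there have product $t$. At a double point, add a coordinate along the double curve. This gives a map to $xy=t$ or $xyz=t$ which is étale on the fibre, hence étale.

Thus on $t=0$ the components and double curves form flat families with locally constant dual complex. Having at worst RDPs is an open condition. The components have nonzero effective anticanonical divisors, so they stay ruled, with irregularity $1-\chi(\mathcal O)$. The defining conditions are therefore open.

Normal polarized surfaces with a fixed Hilbert polynomial are bounded, in characteristic 0 and in characteristic $p$ [Ko, Theorem 2.1.2]. This bounds the K3 fibres and the components. The double curves, their gluing isomorphisms and the gluing data for line bundles vary in families of finite type. Finally, $L_i|_{V_j}=\mathcal O(V_i\cap V_j)$ for $j\ne i$, and $L_i|_{V_i}=\mathcal O(-D_i)$. So both stacks are quasi-compact. ∎

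A model as in (K3) with reducible special fibre defines an object of some $\mathcal K_\tau$, with $L_i=\mathcal O(V_i)$.

### Anticanonical pairs

For the rest of this section, $O$ is a divisorial place of an algebraically closed field $\kappa$, with valuation $w:\kappa^\times\to\mathbb Q$. A *standard polygon* over $O$ is a cycle of copies of $\mathbb P^1_O$ glued along $0$ and $\infty$. Cycles of length one are allowed.

**Lemma 4.2.** *Let $V/\kappa$ be a smooth projective surface and $D\in|-K_V|$. Suppose either that $V$ is rational and $D$ is a cycle or a smooth genus one curve, or that $V$ is birationally ruled over a genus one curve and $D$ is two disjoint sections.*

*Let $\mathcal D/O$ be a smooth proper or standard polygon model of $D$. Assume that $M|_D$ extends to $\mathcal D$ for every $M\in\operatorname{Pic}V$. Let $N$ be a nef $\mathbb Q$-divisor on $V$.*

*Then $V$ has a smooth projective model containing $\mathcal D$ as a relative anticanonical divisor, with $N$ nef on the special fibre.*

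*Proof.* Let $c\ge0$ be the minimum of $(N\cdot\Gamma)/(-K_V\cdot\Gamma)$ over the extremal rational curves $\Gamma$ with $1\le-K_V\cdot\Gamma\le3$. The minimum exists because these ratios have bounded denominators. By the cone theorem, $N'=N+cK_V$ is nef and vanishes on a $K_V$-negative extremal ray.

It suffices to treat $N'$. Indeed, $N=N'+cD$ is then nonnegative on curves of the special fibre not contained in $\mathcal D$, and its degrees on components of $\mathcal D$ are constant. So assume $N=N'$. We use induction on the Picard number and distinguish the kinds of extremal contraction.

Call a smooth point $z\in D$ *integral* if it extends to a section in the smooth locus of $\mathcal D$. This is equivalent to $\mathcal O_D(z)$ extending to $\mathcal D$.

*A $(-1)$-curve $\Gamma\not\subset D$.* It meets $D$ transversally in one point, which is integral by hypothesis. Contract $\Gamma$, apply induction, and blow up the corresponding section.

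*A $(-1)$-curve $\Gamma\subset D$.* Contract it in both $V$ and $\mathcal D$, apply induction, and blow up the resulting nodal section. We obtain a standard polygon model of $D$, which can differ from $\mathcal D$ only by rescaling the coordinate on $\Gamma$ by some $a\in\kappa^\times$. This rescaling multiplies the gluing parameter of $\mathcal O_V(\Gamma)|_D$ by $a^{\pm1}$, because $\Gamma^2=-1$. That bundle extends on both models, so $a$ is a unit and the models agree.

*$V=\mathbb P^2$ and $N\equiv0$.* The extension of $\mathcal O(1)|_D$ has degree three and is positive on every component. It embeds $\mathcal D$ as a cubic in $\mathbb P^2_O$.

*A $\mathbb P^1$-bundle.* Here $N$ is numerically a multiple of the fibre, so we need only extend the ruling. In the irrational case $V=\mathbb P(\mathcal O\oplus M)$, and both the base curve and $M$ extend. For $\mathbb F_1$, use the model of $\mathbb P^2$ and one blow-up as above.

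For $\mathbb F_n$ with $n\neq1$, make elementary transformations at general integral points of a horizontal component of $D$ other than the negative section. They preserve $D$ and the extension hypothesis, and lead to $\mathbb F_1$. The centres of the inverse transformations are again integral points on horizontal components. The rulings through their reductions are therefore not components of the special fibre of $\mathcal D$. So the inverse transformations can be performed over $O$, and they preserve $\mathcal D$. ∎

### Periods

Let $Y/\kappa$ be of Type III. We recall its period homomorphism [Ca, FS]. Orient the dual sphere, and hence the cycles $D_i$. Choose a point $c_e\in C_e$ different from the two triple points. Then

$$\operatorname{Pic}D_i=\bigoplus_{C_e\subset D_i}\mathbb Z[c_e]\ \oplus\ \kappa^\times .$$

Restriction and projection give maps $\psi_i:\operatorname{Pic}\tilde V_i\to\kappa^\times$. Let

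$$\partial:\bigoplus_i\operatorname{Pic}\tilde V_i\longrightarrow\bigoplus_e\mathbb Z$$

record the difference of the degrees on the two sides of each double curve.

The two cycles containing $C_e$ traverse it in opposite directions. So moving $c_e$ by $a\in\kappa^\times$ multiplies $\prod\psi_i$ by $a^{\pm\partial_e}$. In particular $\psi=(\prod\psi_i)|_{\ker\partial}$ does not depend on the $c_e$.

**Proposition 4.3.** *Let $(Y,H,L_i,s_i)\in\mathcal K_\tau(\kappa)$ with $Y$ a Kulikov surface. In Type II, assume that the double curves have good reduction. In Type III, assume that $\psi$ takes values in $O^\times$. Then this object extends to $\mathcal K_\tau(O)$.*

*Proof.* **The double curves.** In Type II take their smooth models. In Type III the homomorphism $w\circ\prod\psi_i$ factors through $\partial$. Since $\mathbb Q$ is divisible, we can move the $c_e$ so that it vanishes. Give $C_e$ the model $\mathbb P^1_O$ in which the triple points and $c_e$ are $0,\infty,1$. In both cases we obtain compatible models $\mathcal D_i$ satisfying the hypothesis of Lemma 4.2.

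**The surface.** Apply that lemma to $\tilde V_i$ and $N=H+\varepsilon K$, with $\varepsilon>0$ small and rational. On the special fibre, $H=N+\varepsilon D_i$ is nef and big. Its null curves are disjoint from $\mathcal D_i$, so they are $(-2)$-curves.

They contract to RDPs, and $H^1(mH)=0$ on the special fibre for $m\gg0$. Hence the relative section ring defines a flat model $\mathcal V_i$ of $V_i$ on which $H$ is ample. Its fibres have only RDPs, all away from $\mathcal D_i$. Glue the $\mathcal V_i$ along the models of the double curves. This gives a flat model $\mathcal Y$ with normal crossings along its double locus.

**The line bundles.** Let $M$ be $H$ or one of the $L_j$. It has an extension $\mathcal M_i$ on each $\mathcal V_i$. On the model of a double curve, or on a standard polygon, two extensions of the same bundle differ by multiplication by a scalar. In Type II we can therefore rescale the $\mathcal M_i$ successively along the chain so that they glue.

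In Type III, the restriction of $M$ to the whole double locus has gluing parameters in $H^1(G,\kappa^\times)$. Here $G$ is the graph of triple points and double curves. The parameters are units on the cycles $D_i$, and these cycles generate $H_1(G,\mathbb Z)$. So this restriction extends over $O$. Rescale each $\mathcal M_i$ to agree with that extension on $\mathcal D_i$, and glue.

**The sections.** For $j\ne i$, write $s_i|_{V_j}$ as $\alpha_{ij}\in\kappa^\times$ times a section cutting out exactly $\mathcal V_i\cap\mathcal V_j$. If $j,k\neq i$ and $V_j,V_k$ share a double curve, then $w(\alpha_{ij})=w(\alpha_{ik})$. Removing one vertex from the dual sphere, or an end from a chain, leaves a connected complex. In those cases, rescaling the extension of $L_i$ makes $s_i$ cut out $\mathcal V_i$.

In Type II there remain the differences

$$\delta_i=w(\alpha_{i,i+1})-w(\alpha_{i,i-1}),\qquad 0<i<n.$$

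Each middle component $\tilde V_j$ is obtained from some $\mathbb P(\mathcal O\oplus M)$ by blowing up points on the two sections. So it has a $\mathbb G_m$-action fixing $D_j$ pointwise. This action descends to $V_j$ and extends by the identity to $Y$.

Linearize $L_i$ for this action. Its weights on the two sides of $V_j$ differ by $\pm L_i\cdot f_j$, where $f_j$ is a general ruling. Hence changing the identification $\mathcal Y_\kappa\cong Y$ by $a\in\mathbb G_m(\kappa)$ changes $\delta_i$ by $(L_i\cdot f_j)\,w(a)$, for a suitable orientation of the action. The number $L_i\cdot f_j$ is $-2$ for $i=j$, is $1$ for $|i-j|=1$, and is $0$ otherwise. This matrix is invertible over $\mathbb Q$, so we can make all $\delta_i$ vanish.

Finally, comparing orders on adjacent components shows that the generically trivial bundles $\omega_{\mathcal Y/O}$ and $\bigotimes L_i$ are trivial. The special fibre has $\chi(\mathcal O)=2$ and $h^0=h^2=1$, so $h^1=0$. It is a Kulikov surface of discrete type $\tau$. ∎

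## 5. The boundary

**Lemma 5.1.** *Let $v$ be a divisorial valuation of a finite extension of $F$, with residue field $k$ and inertia group $I_v$. Let $Y$ be the closed fibre of a $\mathcal K_\tau$-model of $\mathbf X$ at $v$.*

(a) *$Y$ is an RDP K3 surface if and only if $v$ has a centre on $\mathcal S$.*

(b) *Suppose $Y$ is a Kulikov surface. Let $w$ be a divisorial valuation of $k$ whose inertia group acts on $H^2(\mathbf X_\Omega,\mathbb Q_\ell)^{I_v}$ through a finite group. Then the hypothesis of Proposition 4.3 holds at $w$.*

*Proof.* We may make finite extensions. If $Y$ is an RDP K3 surface, then $v$ has a centre on $\mathcal S$ by (K1) and (S1).

Suppose that $Y$ is a Kulikov surface, and resolve its RDPs by (K1). Let $W\subset H^2(\tilde Y_{\bar k},\mathbb Q_\ell)$ be the kernel of restriction to the components. By Mayer–Vietoris, $W=\mathbb Q_\ell$ in Type III and $W=H^1(C_e)$ in Type II. Thus $W$ is nonzero, of weight 0 or 1. Weights make sense because $k$ is finitely generated.

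The nearby cycles of $x_1\cdots x_m=t$ have $R^0\Psi=\mathbb Q_\ell$, and $R^1\Psi$ has stalk $\mathbb Q_\ell(-1)^{m-1}$ at the origin. The kernel of

$$\operatorname{sp}:H^2(\tilde Y_{\bar k},\mathbb Q_\ell)\longrightarrow H^2(\mathbf X_\Omega,\mathbb Q_\ell)^{I_v}$$

is a quotient of $H^0(R^1\Psi)$, so it has weight 2. Therefore $\operatorname{sp}$ is injective on $W$. If $v$ had a centre on $\mathcal S$, the inclusion $\mathbb L_\ell\subset\operatorname{End}(T_\ell A)$ would make the target pure of weight 2. This proves (a).

For (b) in Type II, we see that $H^1(C_e)$ is potentially unramified at $w$. So $C_e$ has potentially good reduction.

In Type III, consider the Mayer–Vietoris sequence

$$0\to\mathbb Q_\ell(1)\to H^2(\tilde Y_{\bar k},\mathbb Q_\ell(1))\to(\ker\partial)\otimes\mathbb Q_\ell\to0.$$

Its extension class at $\gamma\in\ker\partial$ is, up to sign, the Kummer class of $\psi(\gamma)$. Indeed, resolve $\mathbb G_m$ by the units on the components, double curves and triple points. The resulting differential $d_2:\ker\partial\to H^2(S^2,\bar k^\times)$ is $\psi^{\pm1}$, and the Kummer sequence gives the assertion.

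An open subgroup of $I_w$ acts trivially on $\ker\partial$ and on the target of $\operatorname{sp}$. For $\sigma$ in that subgroup, $\sigma-1$ has image in $W\cap\ker(\operatorname{sp})=0$. So each of these Kummer classes is potentially unramified, which means that $w(\psi(\gamma))=0$. ∎

**Theorem 5.2.** *Let $O\subset O_1$ be places of $\Omega$ such that $O/\mathfrak m_{O_1}$ has value group $\mathbb Q$. Suppose that $O_1$ has a centre on $\mathcal S$ and $O$ does not. Then $O$ is $\mathcal K_\tau$-good for some $\tau$.*

*Proof.* Lift $O$ to an étale chart as in (S2). The characters of $E$ are units in $O_1$, so their values at $O$ define a nonzero rational ray in $\sigma$. Pull the chart back to the torus embedding of this ray, and shrink. We obtain a normal integral scheme $T$ with an étale map

$$T\longrightarrow\mathcal Z\times\mathbb G_m^{a}\times\mathbb A^1 .$$

Let $q$ be the last coordinate and $B=\{q=0\}$. We may assume that $B$ is irreducible. It is flat over $\mathbb Z_{(p)}$, contains the centre of $O$, and maps to the boundary. Its complement maps to $\mathcal S$.

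The generic point of $B$ has characteristic zero. Apply (K3) there. By (K1) and (S1) the special fibre is not an RDP K3 surface. So we get a $\mathcal K_\tau$-good place centred in $B$, for some $\tau$. It remains to check condition (ii) of Proposition 3.3 for $B$.

Let $v$ and $w$ be divisorial valuations as in that condition, and let $x\in B$ be the centre of their composite. The closed fibre at $v$ is a Kulikov surface by Lemma 5.1(a). Let $I\supset I_v$ be the inertia group of the composite, so that $I/I_v=I_w$.

The group $I$ acts on $\mathbb L_\ell$ through the maximal pro-$\ell$ quotient of

$$\pi_1\big(\operatorname{Spec}\mathcal O^{\rm sh}_{T,x}[1/q]\big).$$

Since $(T,B)$ is a smooth pair over $\mathcal Z$, relative purity [SGA4, XVI.3] shows that $H^1(-,\mathbb F_\ell)$ of this scheme is one-dimensional. The quotient is therefore $\mathbb Z_\ell(1)$, given by the roots of $q$.

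As $v$ is discrete and $v(q)>0$, the subgroup $I_v$ has open image in this quotient. Thus $I_w$ acts on the $I_v$-invariants through a finite group. Lemma 5.1(b) and Proposition 4.3 now give condition (ii). ∎

## 6. Three criteria for good reduction

By the Tate conjecture [MP1, KM, IIK], a K3 surface has infinite height exactly when its geometric Picard number is 22. We call it supersingular.

**Proposition 6.1.** *A supersingular K3 surface over $k((u))$, with $k$ algebraically closed, has potentially good reduction.*

This is due to Rudakov and Shafarevich for $p\ge5$. Bragg and Lieblich prove it for all odd $p$ [BL, §5]. We give a proof for $p=2$ in §9.

**Lemma 6.2.** *Let $Y$ be a K3 surface over a finitely generated field $k$ of characteristic $p$. Suppose that $\operatorname{Gal}(k^{\rm s}/k\bar{\mathbb F}_p)$ acts on $H^2(Y_{\bar k},\mathbb Q_\ell)$ through a finite group. Then $Y$ has potentially good reduction at every discrete valuation of $k$.*

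*Proof.* By Proposition 6.1 we may assume that $Y$ has finite height. Choose a primitive polarization, and apply (S4) in its degree. Let $C$ be the closure of the period point.

The Kuga–Satake variety has finite geometric monodromy. It is therefore geometrically isogenous to an abelian variety over $\bar{\mathbb F}_p$ [Oo, Theorem 2.1]. Hence $C$ is proper, and the Newton polygon is constant on it.

This polygon is not supersingular, since otherwise the Tate conjecture would give $Y$ Picard number 22. By (2.1), $C$ is a point. The period map is quasi-finite, so $Y_{\bar k}$ is defined over $\bar{\mathbb F}_p$. ∎

The next lemma is a form of the isogeny invariance in [BY]; compare also [Hu]. We include a proof covering every $p$.

**Lemma 6.3.** *Let $R$ be a complete DVR of mixed characteristic with algebraically closed residue field, and fix $\bar K\subset\mathbb C$. Let $X/K$ be a K3 surface with good reduction and $\operatorname{Pic}X_{\bar K}=\mathbb ZL$. Let $r\nmid pL^2$ be a prime. Suppose that $b\in H^2(X_{\mathbb C},\mathbb Z)$ is not divisible by $r$, and that $b\cdot L=0$ and $2r^2\mid b^2$.*

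*Then the "neighbouring" K3 surface $X'$, with Hodge lattice*

$$\{c\in H^2(X_{\mathbb C},\mathbb Z): r\mid c\cdot b\}+\mathbb Z\,b/r,\tag{6.1}$$

*is the geometric generic fibre of a smooth proper algebraic space over $R$.*

*Proof.* Let $\mathcal X$ be a smooth model, with special fibre $X_0$. By smooth proper base change, $b$ defines a $\mu_r$-gerbe on $\mathcal X$. Its Brauer class on $X_{\bar K}$ has order $r$, because $b$ is not a multiple of $L$ modulo $r$. So every twisted sheaf there has rank divisible by $r$.

Consider torsion-free twisted sheaves $E$ of rank $r$, with trivial determinant and $\chi(E,E)=0$. We claim that $X_0$ has a polarization $H_0$ for which none of them is strictly slope semistable. If the Brauer class on $X_0$ is nonzero, any polarization works.

Otherwise these are ordinary sheaves whose fixed first Chern class $D$ is not divisible by $r$. Suppose one is strictly semistable, with stable factors of ranks $r_i$ and first Chern classes $D_i$. The classes $\xi_i=D_i/r_i-D/r$ are nonzero and orthogonal to $H_0$. The Mukai vectors of the factors satisfy $v_i^2\ge-2$, so

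$$\sum r_i\xi_i^2=\sum v_i^2/r_i\ge-2r .$$

By the Hodge index theorem, the possible $\xi_i$ define a locally finite set of walls. Choose $H_0$ off these walls.

Twisted sheaves on $\mathcal X$ form an algebraic stack [Lie]. Take the open substack of sheaves as above, requiring $H_0$-stability on the special fibre. Its objects are simple, so it is a $\mathbb G_m$-gerbe over an algebraic space $M/R$. The two fibres of $M$ are the usual proper moduli spaces, so $M$ is of finite type.

The space $M$ is smooth: the trace $\operatorname{Ext}^2(E,E)\to H^2(\mathcal O)$ is an isomorphism, and the trivial determinant is unobstructed. It is separated because a nonzero map between stable special fibres with the same invariants is an isomorphism.

For properness, take a complete DVR dominating $R$ and a sheaf $E$ over its fraction field. Extend $E$ with torsion-free special fibre, and perform Langton's elementary modifications [HL, §2.B]. These use a polarization only on the special fibre. If they did not terminate, Grothendieck's existence theorem would give a quotient of $E$ of rank strictly between $0$ and $r$. This is impossible. So $M$ is proper.

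By Yoshioka [Yo, Theorems 3.16 and 3.19], $M_{\mathbb C}$ is a K3 surface with Hodge lattice $v^\perp/\mathbb Zv$. Here $v=(r,b,b^2/2r)=re^{b/r}$ lies in the Mukai lattice twisted by $b/r$. Multiplication by $e^{-b/r}$ identifies this quotient with (6.1). The Torelli theorem gives $M_{\mathbb C}\cong X'$. ∎

## 7. The interior

**Theorem 7.1.** *Every place centred on $\mathcal S_{\mathbb F_p}$ is $\mathcal K_{\rm I}$-good.*

*Proof.* In this proof "good" means $\mathcal K_{\rm I}$-good. By (K1) and (K2), a divisorial place is good exactly when $\mathbf X$ has potentially good reduction there. Apply Lemma 3.2 to each component of $\mathcal S$. The centres in characteristic $p$ of places that are not good form a closed set $Z\subset\mathcal S_{\mathbb F_p}$. We show that $Z$ is empty.

**Step 1: no good place is centred in $Z$.**

Let $C$ be a closed point of $\mathcal S_{\mathbb F_p}$, or a connected component of the supersingular locus. At every point of $C$, the variety $A$ is geometrically isogenous to one defined over $\bar{\mathbb F}_p$.

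Consider a model at a divisorial place centred in $C$. The minimal resolution of its closed fibre has finite geometric monodromy. Lemma 6.2 and (K2) verify condition (ii) of Proposition 3.3. So either all places centred in $C$ are good, or none is.

In particular, the open subset $U\cap\pi^{-1}(Z)$ of $\pi^{-1}(Z)$ has no closed points. It is therefore empty.

**Step 2: $Z$ contains no supersingular point.**

Fix a component of $\mathcal S^*$, and localize its ring of global functions at a prime $\mathfrak p$ above $p$. We first show that the supersingular locus over $\mathfrak p$ is connected.

Let $\mathsf R$ be the section ring of an ample power of $\omega$. It is a normal excellent domain, and its completion at $(\mathfrak p,\mathsf R_+)$ is a domain of dimension 21. By (S3), there are homogeneous $f_1,f_2\in\mathsf R_+$ such that the projective scheme $\Pi=V(p,f_1,f_2)$ misses the boundary.

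By Serre vanishing, a power of each section in (S5), restricted to $\Pi\cap N_h$, lifts to $\mathsf R$. Thus $\Pi\cap N_{12}$ is cut out by 14 elements. Since $14\le 21-2$, Grothendieck's connectedness theorem [SGA2, XIII.2.1] shows that it is connected.

Every irreducible component of $N_{12}$ is proper, since supersingular abelian varieties have potentially good reduction. It has dimension at least $19-11=8$, so each component over $\mathfrak p$ meets $\Pi$. This proves connectedness.

By Step 1 it remains to find one good place centred there. The supersingular K3 surface of Artin invariant one exists in every characteristic, and its Néron–Severi lattice contains a hyperbolic plane. It therefore has a primitive class of square $2d$, which we make nef by reflections.

By the flatness in (S4), this surface is a reduction of $\mathbf X$ at a divisorial place of $\Omega$. That place is good, and its centre is supersingular. The moduli space of degree $2d$ K3 surfaces over $\mathbb Q$ is geometrically irreducible. So automorphisms of $\Omega$ over its function field induce all of $\operatorname{Gal}(\bar{\mathbb Q}/\mathbb Q)$, and a conjugate of our place lies over $\mathfrak p$.

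**Step 3: $Z$ is proper.**

Otherwise $Z$ contains a curve having a valuation with no centre on $\mathcal S$. Compose this valuation with a divisorial place $O_1$ centred at the generic point of the curve, extending it to the residue field of $O_1$ with value group $\mathbb Q$. Theorem 5.2 gives a $\mathcal K_\tau$-model over the composite.

Its localization at $O_1$ has an RDP K3 surface as closed fibre, by Lemma 5.1(a). So $O_1$ is good, contradicting Step 1.

**Step 4: $Z$ is empty.**

Suppose not, and choose $h$ maximal with $Z_h=Z\cap N_h\neq\emptyset$. By Steps 2 and 3 and (2.1), the set $Z_h$ is finite. Choose a finite field over which all its geometric points $z$ are defined, together with all homomorphisms between the varieties $A_z$. Fix $z$, and let $\varphi$ be the Frobenius of $A_z$ over this field. Choose a divisorial place $O$ centred at $z$.

Let $r$ be any sufficiently large prime. Each isotropic line in $\mathbb L_{r,z}/r$ determines a neighbouring lattice $\mathbb L'$ as in (6.1). The corresponding Hecke operator produces another $O$-point of $\mathcal S$. Its generic K3 surface $\mathbf X'$ is a neighbour of $\mathbf X$. Its closed point $z'$ comes with a quasi-isogeny $A_z\to A_{z'}$ identifying $\mathbb L'$ with $\mathbb L_{r,z'}$.

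The neighbour relation is symmetric. If $z'\notin Z$, Lemma 6.3 applied to $\mathbf X'$ would make $O$ good, contradicting Step 1. Isogenies preserve slopes, so $z'\in Z_h$.

The quasi-isogeny is therefore defined over our finite field, and $\varphi$ preserves $\mathbb L'$. The original line is the image of $r\mathbb L'$, so $\varphi$ preserves every isotropic line modulo $r$. It thus acts on $\mathbb L_{r,z}/r$ as a scalar. The only scalar in $\mathrm{SO}_{21}$ is $1$, so $\varphi$ acts as a scalar on $T_rA_z/r$.

The characteristic polynomial of $\varphi$ is therefore a power of a linear polynomial modulo almost every prime. Hence it is a power of a linear polynomial, and $A_z$ is supersingular. This contradicts Step 2. ∎

## 8. Proofs of the main results

*Proof of Theorem A.* Choose a primitive ample bundle on $X_{\bar K}$, of degree $2d$. It defines a point $\xi$ on an étale chart of the moduli stack, with residue field $k(\xi)\subset\bar K$.

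By flatness, $\xi$ is a specialization of a generic point of characteristic zero. So there is a divisorial or trivial place $O_1$ of $\Omega$ at which $\mathbf X$ has smooth polarized reduction $X_\xi$. By (S1), $O_1$ has a centre on $\mathcal S$.

The valuation of $\bar K$ restricts to $\overline{k(\xi)}$ with value group $\mathbb Q$ or $0$. Extend it to the residue field of $O_1$ without enlarging the value group. Let $O\subset O_1$ be the composite place. It has residue characteristic $p$.

By Theorem 7.1 or Theorem 5.2, $\mathbf X$ has a model over $O$ in $\mathcal K_{\rm I}$ or in some $\mathcal K_\tau$. Its fibre at $\mathfrak m_{O_1}$ is an RDP K3 surface by Lemma 5.1(a). By the uniqueness in (K2), that fibre is $X_\xi$, with a multiple of the chosen polarization.

Restrict the model to $O/\mathfrak m_{O_1}$. Lemma 3.1(a) gives a model of the same kind over the valuation ring of $\overline{k(\xi)}$, and hence over that of $\bar K$. By finite presentation it descends to the valuation ring of a finite extension of $K$.

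We now have a projective model with trivial dualizing sheaf. After a further extension, resolve its RDPs by (K1). If there is no double locus, the result is smooth.

Otherwise its remaining singularities have the form $xy=\varpi^n$ or $xyz=\varpi^n$, by Lemma 4.1, where $\varpi$ is a uniformizer. Subdivide each edge of the dual complex into $n$ segments and each triangle into $n^2$ triangles. The associated toroidal modification [KKMS] is crepant and strictly semistable in every characteristic. It is a Kulikov model. ∎

*Proof of Corollary B.* Part (1) is proved under (★) in [LM, Theorem 1.3] and [CLL]. For (2), the Kuga–Satake variety has complex multiplication and hence potentially good reduction. Inertia therefore acts on $H^2$ through a finite group, and (1) applies after a finite extension. For (3), Taelman proves full faithfulness unconditionally and essential surjectivity under (★) [Ta]. ∎

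## 9. Supersingular surfaces in characteristic two

These surfaces were studied in depth by Rudakov and Shafarevich [RS]. We give a direct proof of Proposition 6.1 for $p=2$, adapting Shah's treatment of sextics [Sha].

Let $K=\overline{k((u))}$, with valuation ring $O$ and maximal ideal $\mathfrak m$. By Shimada [Shi], our surface is the resolution of a double plane $w^2=G(x,y,z)$ with 21 nodes. By (K1), it suffices to extend this double plane to a family of RDP K3 surfaces.

We consider sextics modulo squares, as a representation of $\mathrm{SL}_3$. Put $Q=xz+y^2$. We use two facts.

**(a)** Suppose $w^2=g(s,t)$ is normal, with a singularity at the origin that is not an RDP. After a linear change and deletion of square monomials, $g\in(s,t)^4$ or $g\in(s,t^2)^3$ [Lip, §24].

**(b)** Modulo squares, a binary quartic has the form $st(\alpha s+\beta t)^2$. It is $\mathrm{SL}_2$-equivalent to a multiple of $st^3$, and in particular unstable.

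The sextic $G$ is stable. Otherwise, in suitable coordinates, there are weights $r_x\ge r_y\ge r_z$, not all zero and of sum zero, for which every monomial of $G$ has nonnegative weight. Then $xz^5$, $yz^5$ and $xyz^4$ are absent. The point $(0:0:1)$ would be a singularity worse than a node.

**Step 1: reduction to a triple conic.** Suppose a sextic $G_0$ over $k$ defines a surface that does not have only RDPs. We claim that successive one-parameter limits take it to a multiple of $Q^3$, possibly zero.

In the normal case use (a). A quadruple point gives a limit $z^2f_4(x,y)$, which is unstable by (b). In the other case, the weights $(1,0,-1)$ give a limit $\alpha x^3z^3+\beta xzy^4$. This is equivalent to a multiple of $Q^3$ if $\alpha\beta\neq0$, and is unstable otherwise.

In the non-normal case write $G_0=yz\,a^2+zx\,b^2+xy\,c^2$, with $a,b,c$ quadrics. The singular points are those where $(a^2,b^2,c^2)$ is proportional to $(x,y,z)$. A rational map factoring through Frobenius cannot fix a curve pointwise. So $a,b,c$ have a common factor.

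If they have a common linear factor $x$, then $G_0$ has a limit $x^2f_4(y,z)$, which is unstable. Otherwise we may take the common factor to be $Q$. Applying (b) on this conic gives $G_0\equiv\alpha Q^3+\beta Q^2xy$, whose limit is $\alpha Q^3$. This proves the claim.

By semistable reduction in geometric invariant theory, some $\mathrm{GL}_3(K)$-translate of $G$ is integral with semistable reduction. We can replace that reduction by any one-parameter limit, by evaluating the subgroup at an element of sufficiently small positive valuation. So either we are done, or we may assume that $G$ reduces to $Q^3$ and that $Q^3$ is semistable.

**Step 2: a minimal presentation.** Consider presentations, modulo squares,

$$gG\equiv Q^3+\epsilon cQ^2+\epsilon^2aQ+\epsilon^3b,\tag{9.1}$$

where $g\in\mathrm{GL}_3(K)$ and $c,a,b$ are forms over $O$ of degrees $2,4,6$. One exists with $\epsilon=\epsilon_0\in\mathfrak m$. Restrict to $|\epsilon|\le|\epsilon_0|$.

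An invariant not vanishing at $Q^3$ determines $|\det g|$. The $\mathrm{SL}_3$-orbit map of the stable vector $G$ is finite, so $g$ is bounded. The presentations are therefore the points of an affinoid space. On it $\epsilon$ never vanishes, since $Q^3$ is not stable. By the maximum principle, we can choose a presentation with $|\epsilon|$ minimal.

It defines a flat model in $\mathbb P(1,1,1,2,3)_O$:

$$Q=\epsilon\xi,\qquad w^2=\xi^3+c\xi^2+a\xi+b .$$

The special fibre has a node at $x=y=z=0$. Elsewhere it is a Weierstrass surface over the conic $(x,y,z)=(t^2,st,s^2)$. Its coefficients $\bar c,\bar a,\bar b$ are binary forms of degrees $4,8,12$.

Without changing $\epsilon$, we may add squares and apply automorphisms of the conic. We may also translate $\xi$ by any quadratic form $h$ over $O$. Indeed, $Q+\epsilon h$ is equivalent to $Q$ by a matrix congruent to the identity, since the orbit map onto nondegenerate quadratic forms is flat.

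**Step 3: the special fibre has only RDPs.** Suppose not. We show that these operations achieve

$$t^3\mid\bar c,\qquad t^5\mid\bar a,\qquad t^7\mid\bar b.\tag{9.2}$$

If the fibre is normal, (a) gives $t^2\mid\bar c$, $t^4\mid\bar a$ and $t^6\mid\bar b$. Translate $\xi$ by a multiple of $s^2t^2$ to remove the $t^4$ term of $\bar a$. Deleting squares then gives (9.2).

If it is not normal, first arrange $\bar c=0$. In the chart $s=1$, the singular locus is given by $\xi^2=\bar a$ and $\bar a'\xi=\bar b'$. It dominates the base, so $\bar a(\bar a')^2=(\bar b')^2$. If $\bar a'\neq0$, this would make $\bar a$ a square, which is absurd. Hence $\bar a'=\bar b'=0$.

Thus $\bar a=e^2$ for a binary quartic $e$, and $\bar b$ is a square. Translating $\xi$ by $f^2$ replaces $e$ by $e+f^2$ and leaves $\bar b,\bar c$ squares. By (b) we can arrange $t^6\mid\bar a$ and $\bar b=\bar c=0$. So (9.2) holds again.

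In (9.1), a multiple of $Q$ in $b$ can be moved into $a$, and one in $a$ into $c$, gaining a factor $\epsilon$ each time. A multiple of $Q$ in $c$ can be absorbed by rescaling $g$. By (9.2), we may therefore assume that every monomial of $c,a,b$ of nonpositive weight for $(1,0,-1)$ has coefficient in $\mathfrak m$.

Now substitute $(\delta x,y,\delta^{-1}z)$, with $|\delta|<1$ close to 1. This preserves $Q$ and puts all coefficients of $c,a,b$ in $\mathfrak m$. We can then decrease $|\epsilon|$ in (9.1), contradicting minimality. ∎
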